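\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ov}{\overline}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\z}{\zeta}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Gravity waves with stagnation points on the surface]{Optimal regularity of steady gravity water waves with stagnation points on the free surface}
\author{Claude}
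\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we determine the optimal regularity of classical two-dimensional steady gravity water waves with a real-analytic vorticity function, when stagnation points are allowed on the free surface.
We prove that the wave profile always belongs to the Gevrey class of order $4/3$.
It is real-analytic near every nondegenerate stagnation point, and of Gevrey order $2m/(2m-1)$ near a point where the surface velocity vanishes to order $m\geq2$.
Furthermore, for every constant vorticity and every $m\geq 2$ we construct a periodic flow whose free surface is smooth but not real-analytic at such a point.
These flows show that the exponent $4/3$ cannot be lowered, even in the irrotational case.
\end{abstract}

\subjclass[2020]{76B15; 35R35, 35B65, 34M40}

\maketitle

\section{Introduction}

In this paper we study the free surface of a two-dimensional steady flow of an ideal fluid under gravity, in the absence of surface tension.
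The flow may be rotational, and we ask how regular a classical solution has to be if the fluid is allowed to come to rest, relative to the wave, at points of the surface.

Such points are called stagnation points, and by Bernoulli's law they are the highest points of the profile.
The best known example is the $120^\circ$ corner of the extreme Stokes wave \cite{AFT,Pl}.
For rotational flows, the possible asymptotic shapes at a stagnation point have been analysed in \cite{VW}, and more recently in \cite{DY}, for stream functions which do not change sign.
When the stream function does change sign, the surface can pass through a stagnation point without forming a corner.
This happens where a dividing streamline meets the surface, as in the flows above a submerged sink computed in \cite{HF}.

Away from stagnation points the regularity theory is well developed.
Lewy \cite{L1} proved that the surface of an irrotational flow is real-analytic there, and the results of \cite{KN,KNS} give the same conclusion for real-analytic vorticity functions.
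For periodic waves without stagnation, the analyticity of the streamlines was established in \cite{CE}, and that of the profile was extended to H\"older continuous and to integrable vorticity functions in \cite{CLW} and \cite{EM}.
Waves with critical layers are covered by \cite{CV} for constant and by \cite{AV} for affine vorticity, provided that no stagnation point lies on the surface.
If surface tension is present this proviso is not needed: the profile is then real-analytic for every bounded, non-increasing, real-analytic vorticity function \cite{M}.
For pure gravity waves, however, the free boundary problem is no longer elliptic at a stagnation point.
To our knowledge it has remained open whether a classical profile must be real-analytic, or even infinitely differentiable, at such a point.

We settle this question.
Unless the surface is flat, the surface velocity vanishes at each stagnation point to a finite order $m$.
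If $m=1$, the profile is real-analytic.
If $m\geq2$, it is of Gevrey order $2m/(2m-1)$, and it can fail to be real-analytic.
For even $m$, which is the case of symmetric crests, we show that this order is attained.
Hence the optimal regularity of classical steady gravity waves is the Gevrey class of order $4/3$.
The regularity theorem is local, so it applies to periodic and solitary waves of any depth, and to flows over topography or past submerged bodies.
When the vorticity is not zero, our examples are periodic flows over a real-analytic and nearly flat bed.
We do not know whether there are such examples over an exactly flat bed.

As in \cite{L1}, we read the boundary conditions as a first order differential equation along the surface, and solve this equation for complex values of the independent variable (for constant vorticity and without stagnation, this possibility is noted in \cite{CV}).
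The vorticity is handled by the complex Volterra equations of Vekua \cite{Ve} and Lewy \cite{L2}.
The difficulty is that a stagnation point is an irregular singular point of the equation.
We obtain $m$ solutions in $m$ adjacent sectors of the fluid, and we identify the outer two with the profile by means of a monotone quantity, which reflects the growth of short waves on a current that slows down, cf.\ \cite{BG}.
Neighbouring solutions differ by exponentially small terms, and Gevrey estimates follow as in the Ramis--Sibuya theorem \cite{Ba}.
A related Stokes phenomenon, for expansions in the Froude number, is known from formal asymptotics \cite{CVB}.

The paper is arranged as follows.
Section \ref{S:1} contains the equations and the regularity result, Theorem \ref{MT:1}.
In Section \ref{S:2} we derive a nonlocal differential equation for the profile near a stagnation point, and in Section \ref{S:3} we solve it and prove Theorem \ref{MT:1}.
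The non-analytic waves, Theorem \ref{MT:2}, are constructed in the last section.

\section{The governing equations and the regularity result}\label{S:1}

Let $I\subset\R$ be an open interval and let $\underline\eta<\eta$ be continuous functions on $I$.
In a frame moving with the wave, the fluid and its free surface are
\[
\Omega:=\{(x,y):x\in I,\ \underline\eta(x)<y<\eta(x)\},\qquad \Gamma:=\{(x,\eta(x)):x\in I\}.
\]
The relative velocity is $(\psi_y,-\psi_x)$, where the stream function $\psi$ solves
\begin{equation}\label{P}
\left\{
\begin{array}{rcll}
\Delta\psi&=&\gamma(\psi)&\text{in }\Omega,\\
\psi&=&0&\text{on }\Gamma,\\
|\nabla\psi|^2+2gy&=&Q&\text{on }\Gamma.
\end{array}
\right.
\end{equation}
Here $g>0$ is the constant of gravity, $Q\in\R$, and $\gamma$ is the vorticity function.
Nothing is prescribed on the rest of $\p\Omega$.
A solution is called \emph{classical} if
\[
\eta\in C^2(I)\qquad\text{and}\qquad\psi\in C^2(\Omega\cup\Gamma),
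\]
and a \emph{stagnation point} is a zero of $\nabla\psi$.

For $\alpha\geq1$, the Gevrey class $G^\alpha(I)$ consists of the functions $u\in C^\infty(I)$ which satisfy, on each compact subinterval and for some $C>0$,
\[
|u^{(n)}|\leq C^{n+1}(n!)^\alpha\qquad\text{for all }n\geq0.
\]
Thus $G^1$ is the class of real-analytic functions.
Each $G^\alpha$ is closed under composition and under inversion of functions with non-vanishing derivative \cite{Ko}.

\begin{thm}\label{MT:1}
Let $\gamma$ be real-analytic near $0$ and let $(\eta,\psi)$ be a classical solution of \eqref{P}. Then
\[
\eta\in G^{4/3}(I).
\]
More precisely, assume that $\eta$ is not constant and that $(x_0,\eta(x_0))$ is a stagnation point.
Then there are $a>0$ and an integer $m\geq1$, the order of the stagnation point, with
\begin{equation}\label{order}
\eta(x)=\eta(x_0)-a(x-x_0)^{2m}(1+o(1))\qquad\text{as }x\to x_0,
\end{equation}
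and the following holds:
\begin{itemize}
\item[$(i)$] if $m=1$, then $\eta$ is real-analytic near $x_0$;
\item[$(ii)$] if $m\geq2$, then $\eta$ is of class $G^{2m/(2m-1)}$ near $x_0$.
\end{itemize}
\end{thm}

\begin{remark}
At a stagnation point on $\Gamma$ we have $\eta'=0$, and differentiating $\psi(x,\eta(x))=0$ twice gives $\psi_{xx}=0$.
By Bernoulli's condition, $m=1$ therefore holds exactly when $\det D^2\psi=-\psi_{xy}^2\neq0$, that is, when the stagnation point is nondegenerate.
The proof of Theorem \ref{MT:1} applies without change to $\Delta\psi=\gamma(y,\psi)$ with $\gamma$ real-analytic, and so it covers stratified flows as well.
\end{remark}

Near a point of $\Gamma$ where $\nabla\psi\neq0$, the profile of a classical solution is real-analytic by \cite[Theorem 2]{KN}; see also \cite{KNS} and \cite[Section 2]{AV}.
We thus only have to study a neighbourhood of a stagnation point.

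\section{A nonlocal differential equation for the wave profile}\label{S:2}

We place the stagnation point at the origin, so that $Q=0$, $\eta\leq0$, and $\eta(0)=\eta'(0)=0$.
After multiplying $\psi$ by a constant we may assume that $2g=1$.
We identify $(x,y)$ with $z=x+iy$ and write
\[
D_r^-:=\{\z\in\C:|\z|\leq r,\ \im\z\leq0\},\qquad F^*(\z):=\ov{F(\bar\z)}.
\]
The radius $r_0>0$ below will be decreased finitely many times, and $C$ denotes positive constants which depend only on the solution.

Choose a small simply connected $C^2$ subdomain of $\Omega$ whose boundary contains a neighbourhood of $0$ in $\Gamma$, and a conformal map $Z$ from the lower half-plane onto it with $Z(0)=0$.
By the Kellogg--Warschawski theorem \cite[Chapter 3]{Po}, $Z\in C^{1+\beta}(D^-_{r_0})$ for all $\beta\in(0,1)$ and $Z'(0)\neq0$.
Since the tangent at $0$ is horizontal and the fluid lies beneath it, $Z'(0)>0$, and we normalise $Z'(0)=1$.
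From now on $x$ stands for a real value of $\z$, and we set
\[
Y(x):=\im Z(x),\qquad W(x):=(\psi_y+i\psi_x)(Z(x)).
\]
The two boundary conditions in \eqref{P} become
\begin{equation}\label{BC}
\im(WZ')=0,\qquad |W|^2=-Y.
\end{equation}
They imply $W^2Z'=|W|^2\ov{Z'}=-Y(Z'-2iY')$, that is
\begin{equation}\label{ODE}
i(Y^2)'=Z'(Y+W^2).
\end{equation}

In order to express $W$ through $Y$ and holomorphic functions, we first subtract a laminar flow.
Let $\psi_0$ be the solution of $\psi_0''=\gamma(\psi_0)$, $\psi_0(0)=\psi_0'(0)=0$, which is holomorphic near $0$, and put
\[
\omega:=\gamma(0),\qquad \phi:=\psi\circ Z-\psi_0(\im Z),\qquad N(y,u):=\frac{\gamma(\psi_0(y)+u)-\gamma(\psi_0(y))}{4}.
\]
There is $\delta>0$ such that $N$ is holomorphic for $|y|,|u|\leq\delta$, where it satisfies
\begin{equation}\label{N}
|N|+|N_y|\leq C|u|,\qquad |N_u|\leq C.
\end{equation}
We have $\phi(0)=0$ and
\begin{equation}\label{phi}
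\phi_{\z\bar\z}=|Z'|^2N(\im Z,\phi)\quad\text{for }\im\z<0,\qquad 2i\phi_\z=Z'(W-\psi_0'(Y))\quad\text{for }\im\z=0.
\end{equation}

\begin{lemma}\label{L:1}
Either $W$ vanishes identically near $0$, or there are an integer $m\geq1$ and $c\in\R\setminus\{0\}$ such that, with $a:=c^2$,
\begin{gather}
2i\phi_\z=c\z^m\big(1+O(|\z|^{1/2})\big),\label{as1}\\
Y(x)=-ax^{2m}(1+o(1)),\qquad Y'(x)=-2max^{2m-1}(1+o(1)).\label{as2}
\end{gather}
\end{lemma}

\begin{proof}
Write $\psi_0'(y)=y\ell(y)$. By \eqref{BC} and \eqref{phi}, on the real axis
\begin{equation}\label{obl}
2i\phi_\z=WZ'\big(1+\ell(Y)\ov W\big).
\end{equation}
The function $\arg(1+\ell(Y)\ov W)$ is $C^1$ near $0$ and vanishes at $0$.
A Cauchy integral provides a function $H$, holomorphic in the lower half-plane and $C^\beta$ up to the boundary for all $\beta<1$, whose imaginary part has these boundary values near $0$.
Then $F:=2i\phi_\z e^{-H}$ is real on the real axis.
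We extend $F$ and $\phi$ to a disc by $F(\bar\z)=\ov{F(\z)}$ and $\phi(\bar\z)=\phi(\z)$.
The vector $v:=(F,\phi)$ is continuous, and off the real axis $|v_{\bar\z}|\leq C|v|$ by \eqref{N} and \eqref{phi}.
Hence $v_{\bar\z}=\mathsf Av$ in the sense of distributions on the whole disc, with a bounded measurable complex $2\times2$ matrix $\mathsf A$.

We now use Carleman's similarity principle, cf.\ \cite{FHS}.
Let $\mathcal C$ be the solid Cauchy transform of a disc centred at $0$.
If the disc is small, the equation $M=\mathrm{Id}+\mathcal C(\mathsf AM)$ has a bounded solution with $\|M-\mathrm{Id}\|_\infty<1/2$.
Both $M$ and $v$ are locally in $W^{1,p}$ for all $p<\infty$, and $(M^{-1}v)_{\bar\z}=0$.
So $M^{-1}v$ is holomorphic, and it vanishes at $0$.
If it vanishes identically, then so does $W$, by \eqref{obl}.
Otherwise $v=\z^mv_1$ with $m\geq1$, $v_1(0)\neq0$, and $v_1\in C^\beta$ for all $\beta<1$.
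In this case $|\nabla\phi|\leq C|F|$ gives $\phi=O(|\z|^{m+1})$, so it is the first component of $v_1(0)$ which is not zero.
This component is real, and so is $H(0)$.
Thus $2i\phi_\z=\z^mA(\z)$ with $A\in C^\beta$ and $c:=A(0)\in\R\setminus\{0\}$, which proves \eqref{as1}.

By \eqref{BC} and \eqref{obl}, $Y=-x^{2m}A_1(x)$ with $A_1\in C^\beta$ and $A_1(0)=a$.
Since also $Y'\in C^\beta$, we get
\[
Y'(x)=\frac{Y(x+x^{2m})-Y(x)}{x^{2m}}+O(|x|^{2m\beta})=-2max^{2m-1}(1+o(1))+O(|x|^{2m\beta}).
\]
Choosing $\beta>1-1/(2m)$ we obtain \eqref{as2}.
\end{proof}

Consider the set of points of $\Gamma$ near which $\nabla\psi$ vanishes identically on $\Gamma$.
It is open, and it is closed because in the second case of Lemma \ref{L:1} the stagnation point is isolated on $\Gamma$.
The first case therefore occurs only if $\eta$ is constant on $I$.
We assume from now on that the second case holds, which gives \eqref{order}.

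Next, we extend $\phi$ to a holomorphic function of two variables. All integrals are taken along segments.

\begin{lemma}\label{L:2}
For small $r_0$ there are functions $h\in C^1(D^-_{r_0})$ and $\Phi$, the latter continuous for $\z,\bar\xi\in D^-_{r_0}$, both holomorphic in the interior, such that $h(0)=0$, $|\Phi|\leq\delta$, $\Phi(\z,\bar\z)=\phi(\z)$, and
\begin{equation}\label{Vek}
\Phi(\z,\xi)=h(\z)+h^*(\xi)+\int_0^\z\!\!\int_0^\xi N\Big(\frac{Z(s)-Z^*(t)}{2i},\Phi(s,t)\Big)\,dZ^*(t)\,dZ(s).
\end{equation}
Moreover,
\begin{equation}\label{f}
f:=2ih'/Z'=c\z^m\big(1+O(|\z|^{1/2})\big).
\end{equation}
\end{lemma}

\begin{proof}
Fix a smooth bounded convex domain $\cO$ in the lower half-plane with $[-1,1]\subset\p\cO$, and let $\cO_\e:=\e\cO$.
We work in the real Banach space, with the maximum norm, of the functions $\Phi$ which are continuous for $\z,\bar\xi\in\ov{\cO_\e}$, holomorphic in the interior, and satisfy $\Phi(\bar\xi,\bar\z)=\ov{\Phi(\z,\xi)}$.
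For $\|\Phi\|\leq\delta$ and small $\e$, the double integral $\cT\Phi$ in \eqref{Vek} lies in this space and is $C^1$ up to the boundary.
By \eqref{N} we have $\cT0=0$ and
\[
\|\cT\Phi_1-\cT\Phi_2\|+\e\|\nabla(\cT\Phi_1-\cT\Phi_2)\|\leq C\e^2\|\Phi_1-\Phi_2\|.
\]
Let $h_\Phi$ be the holomorphic function in $\cO_\e$ with
\[
2\re h_\Phi(\z)=\phi(\z)-\cT\Phi(\z,\bar\z)\quad\text{on }\p\cO_\e,\qquad h_\Phi(0)=0.
\]
The boundary data are real and vanish at $0$.
By Privalov's theorem on conjugate functions and scaling, $h_\Phi$ is continuous up to the boundary and bounded by $C\e$ times the Lipschitz constant of the data.
Hence, for small $\e$, the map $\Phi\mapsto h_\Phi(\z)+h_\Phi^*(\xi)+\cT\Phi$ is a contraction of the ball $\|\Phi\|\leq\delta$.
Let $\Phi$ be its fixed point and $h:=h_\Phi$.
The real function $\Phi(\z,\bar\z)$ solves the first equation of \eqref{phi} and equals $\phi$ on $\p\cO_\e$.
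Its difference $u$ from $\phi$ satisfies $|\Delta u|\leq C|u|$, so $\|u\|\leq C\e^2\|u\|$ by the maximum principle, and $u=0$ if $\e$ is small.

Differentiating \eqref{Vek} we find
\begin{equation}\label{hp}
\phi_\z(\z)=h'(\z)+Z'(\z)\int_0^{\bar\z}N\Big(\frac{Z(\z)-Z^*(t)}{2i},\Phi(\z,t)\Big)\,dZ^*(t),
\end{equation}
so $h'$ is continuous up to the boundary.
Let $\mu(r)$ be the maximum of $|\Phi|$ for $|\z|,|\xi|\leq r$.
From \eqref{as1} and \eqref{hp} we get $|h'|\leq Cr^m+Cr\mu(r)$ on $D_r^-$, and then $\mu(r)\leq Cr^{m+1}+Cr^2\mu(r)$ by \eqref{Vek}.
Thus $\mu(r)\leq Cr^{m+1}$ for small $r$, the last term of \eqref{hp} is $O(|\z|^{m+2})$, and \eqref{f} follows.
\end{proof}

We can now define the velocity which belongs to a complex candidate for the profile.
Given $\z\in D^-_{r_0}$, we call a complex-valued $C^1$ function $V$ on the segment $[0,\z]$ \emph{admissible} if
\[
|V(t)|\leq2a|t|^{2m}\qquad\text{and}\qquad|V'(t)|\leq1.
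\]
For such $V$ we put $S_V:=Z-2iV$ and consider, for $s\in[0,\z]$ and $t\in[0,s]$, the equation
\begin{equation}\label{U}
\begin{aligned}
U(s,t)&=h(s)-h(t)-\psi_0(V(t))+\int_t^s\!\!\int_0^t\cN(s',t')\,dS_V(t')\,dZ(s'),\\
\cN(s,t)&:=N\Big(\frac{Z(s)-S_V(t)}{2i},U(s,t)\Big).
\end{aligned}
\end{equation}
If $r_0$ is small, independently of $V$, the contraction principle gives a unique continuous solution with $|U|\leq\delta$. We define
\begin{equation}\label{W}
W[V](\z):=f(\z)+\psi_0'(V(\z))+2i\int_0^\z\cN(\z,t)\,dS_V(t).
\end{equation}
This number depends only on the values of $V$ on $[0,\z]$.

\begin{lemma}\label{L:3}
For small $r_0$ the following holds, uniformly for admissible functions.
\begin{itemize}
\item[$(a)$] $W[V](\z)=c\z^m\big(1+O(|\z|^{1/2})\big)$.
\item[$(b)$] $\big|W[V_1]-W[V_2]-\omega(V_1-V_2)\big|(\z)\leq C|\z|^{m+1}\max_{[0,\z]}|V_1-V_2|$.
\item[$(c)$] On the real axis, $Y$ is admissible and $W[Y]=W$.
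\item[$(d)$] Let $\Sigma\subset D^-_{r_0}$ be compact, and let $\Sigma$ and its interior be invariant under multiplication by numbers in $(0,1]$.
If $V$ and $V'$ are continuous on $\Sigma$ and holomorphic in its interior, and $V$ is admissible on each segment $[0,\z]\subset\Sigma$, then $W[V]$ is continuous on $\Sigma$ and holomorphic in its interior.
\end{itemize}
\end{lemma}

\begin{proof}
Let $r:=|\z|$. By \eqref{N}, \eqref{f}, and \eqref{U}, $\max|U|\leq Cr^{m+1}+Cr^2\max|U|$, so $|U|\leq Cr^{m+1}$.
Differentiating \eqref{U} in $t$ we also get $|\p_tU|\leq Cr^m$. Consequently,
\begin{equation}\label{cN}
|\cN|\leq Cr^{m+1},\qquad|\p_t\cN|\leq Cr^m.
\end{equation}
The last two terms of \eqref{W} are therefore $O(r^{2m})$ and $O(r^{m+2})$, which proves $(a)$.

For $(b)$, let $d:=\max|V_1-V_2|$ and $u:=\max|U_1-U_2|$.
An integration by parts and \eqref{cN} bound $\int_0^t\cN_1\,d(S_{V_1}-S_{V_2})$ by $Cr^{m+1}d$, while $|\cN_1-\cN_2|\leq Cr^{m+1}d+Cu$ by \eqref{N}. Hence
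\begin{equation}\label{diff}
\Big|\int_0^t\cN_1(s,\cdot)\,dS_{V_1}-\int_0^t\cN_2(s,\cdot)\,dS_{V_2}\Big|\leq Cr^{m+1}d+Cru.
\end{equation}
Inserting this into \eqref{U} yields $u\leq Cr^{2m}d+Cr^{m+2}d+Cr^2u$, so $u\leq Cr^{m+1}d$.
Now $(b)$ follows from \eqref{diff} and from $\psi_0''(y)=\omega+O(y)$.

If $V=Y$, then $S_Y=\ov Z=Z^*$ on the real axis and $\Phi(t,t)=\phi(t)=-\psi_0(Y(t))$.
Subtracting \eqref{Vek} at $(t,t)$ from \eqref{Vek} at $(s,t)$, we see that $\Phi$ solves \eqref{U}.
Thus $U=\Phi$, and $(c)$ follows from \eqref{hp} and \eqref{phi}.

Finally, write $s=\lambda_1\z$ and $t=\lambda_2\z$ with $0\leq\lambda_2\leq\lambda_1\leq1$.
The Picard iterates for \eqref{U} are continuous in $(\lambda_1,\lambda_2,\z)$, holomorphic in $\z$ in the interior of $\Sigma$, and converge uniformly. This gives $(d)$.
\end{proof}

By \eqref{ODE} and Lemma \ref{L:3}$(c)$, the profile $V=Y$ solves, on the real axis,
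\begin{equation}\label{E}
i(V^2)'=Z'\big(V+W[V]^2\big),
\end{equation}
and this equation makes sense throughout $D^-_{r_0}$.

\section{Continuation into the fluid and the proof of the regularity result}\label{S:3}

We set $k:=2m-1$, write $\z=re^{-i\vartheta}$ with $0\leq\vartheta\leq\pi$, and introduce the variable
\[
\tau:=-\frac{i}{2ak\z^k}=\frac{e^{i(k\vartheta-\pi/2)}}{2akr^k},\qquad\frac{d\tau}{d\z}=\frac{i}{2a\z^{2m}}.
\]
It is negative exactly on the $m-1$ rays
\begin{equation}\label{rays}
\vartheta=\vartheta_j:=\frac{(4j-1)\pi}{2k},\qquad1\leq j\leq m-1.
\end{equation}
With $\vartheta_0:=0$, $\vartheta_m:=\pi$, and a large constant $L$, we define the sectors
\[
\Sigma_j:=\{0\}\cup\big\{\z\neq0:\ \vartheta_{j-1}\leq\vartheta\leq\vartheta_j,\ |\re\tau|+|\im\tau|\geq L\big\},\qquad1\leq j\leq m.
\]
They are as in Lemma \ref{L:3}$(d)$, and their union contains a half-disc $D_r^-$.
On $\Sigma_j$ we use $\tau$ as a coordinate, with $\arg\tau:=k\vartheta-\pi/2-2\pi(j-1)$.
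This argument ranges over $[-\pi,\pi]$, except that the lower limit is $-\pi/2$ if $j=1$, and the upper limit is $\pi/2$ if $j=m$.
The edges $\arg\tau=\pm\pi$ are regarded as distinct.

\begin{prop}\label{P:1}
If $L$ is large, then \eqref{E} has in each $\Sigma_j$ an admissible solution
\[
V_j=-a\z^{2m}\big(1+O(|\z|^{1/4})\big)
\]
which is $C^1$ on $\Sigma_j$ and holomorphic in its interior. For $1\leq j\leq m-1$ we have
\begin{equation}\label{jump}
|V_j-V_{j+1}|\leq C\exp\big(-|\z|^{-k}/C\big)\qquad\text{on }\Sigma_j\cap\Sigma_{j+1}.
\end{equation}
\end{prop}

\begin{proof}
Let a dot denote $d/d\tau$.
Let $\cP$ be the set of functions $p$, holomorphic in the interior of $\Sigma_j$, for which $p$ and $\dot p$ are continuous on $\Sigma_j$ and $|p|+|\dot p|\leq|\z|^{1/4}$.
It is complete for the norm $\max(|p|+|\dot p|)$.
For $p\in\cP$ the function $V:=-a\z^{2m}(1+p)$ satisfies
\[
2iV'=\dot p-4ima\z^k(1+p),
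\]
so it is admissible if $L$ is large.
Put $\Theta[p]:=W[V]^2/(a\z^{2m})$. After division by $V$, equation \eqref{E} becomes
\begin{equation}\label{p}
\dot p=p+R[p],\qquad R[p]:=\frac{(Z'-1-p)p+Z'(1-\Theta[p])}{1+p}+4ima\z^k(1+p).
\end{equation}
By Lemma \ref{L:3}, $R[p]$ is continuous on $\Sigma_j$ and holomorphic in its interior, and
\begin{equation}\label{R}
|R[p](\z)|\leq C|\z|^{1/2},\qquad|R[p]-R[\tilde p]|(\z)\leq C|\z|^{1/4}\max_{[0,\z]}|p-\tilde p|,
\end{equation}
with $C$ independent of $L$. We define
\[
(JR)(\tau):=-\int_{\tau+e^{\pm i\pi/4}[0,\infty)}e^{\tau-\tau'}R(\tau')\,d\tau'\qquad\text{for }\pm\arg\tau\geq0.
\]
Along the path of integration $|\re\tau'|+|\im\tau'|$ does not decrease.
The path therefore stays in $\Sigma_j$, and the corresponding points $\z'$ satisfy $|\z'|\leq\sqrt2|\z|$.
For $\arg\tau=0$ the two definitions agree by Cauchy's theorem.
So $JR$ is continuous on $\Sigma_j$, holomorphic in its interior, and $(JR)\dot{}=JR+R$.
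The kernel has $L^1$ norm $\sqrt2$.
It follows from \eqref{R} that $p\mapsto JR[p]$ is a contraction of $\cP$ if $L$ is large.
Its fixed point $p_j$ solves \eqref{p}, and we set $V_j:=-a\z^{2m}(1+p_j)$.

On $\Sigma_j\cap\Sigma_{j+1}$ we have $\tau=-T$ with $T\geq L$.
Let $u(T):=p_j-p_{j+1}$ and $\hat u(T):=\sup_{T'\geq T}|u(T')|$.
For large $L$, \eqref{p} and \eqref{R} give $|du/dT+u|\leq\hat u/4$. Thus
\[
|u(T')|\leq e^{-(T'-T)}|u(T)|+\hat u(T)/4\qquad\text{for }T'\geq T.
\]
In particular $\hat u(T+2)\leq\hat u(T)/2$, which implies \eqref{jump}.
\end{proof}

Since \eqref{E} is singular at $\z=0$, the usual uniqueness theorem does not tell us that $V_1$ and $V_m$ continue the given profile. This is the purpose of the next result.

\begin{prop}\label{P:2}
We have $Y(x)=V_1(x)$ for small $x>0$, and $Y(x)=V_m(x)$ for small $x<0$.
\end{prop}

\begin{proof}
Let $V:=V_1$ for $x>0$ and $V:=V_m$ for $x<0$, and put
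\[
\rho:=1-V/Y,\qquad\hat\rho(x):=\sup\{|\rho(\lambda x)|:0<\lambda\leq1\}.
\]
By \eqref{as2}, $\rho\to0$ as $x\to0$, and $\max_{[0,x]}|Y-V|\leq C|Y(x)|\hat\rho(x)$. Lemma \ref{L:3} gives
\[
W^2-W[V]^2=2W(W-W[V])-(W-W[V])^2=2\omega WY\rho+O(Y^2\hat\rho).
\]
Because $WZ'$ is real and $\im Z'=Y'$, we have $Z'(1+2\omega W)=\kappa+iY'$ with a real function $\kappa$.
Subtracting the equations \eqref{E} for $Y$ and $V$, we thus get
\[
i\big(Y^2(2\rho-\rho^2)\big)'=(\kappa+iY')Y\rho+O(Y^2\hat\rho),
\]
or, after dividing by $2iY^2$,
\[
(1-\rho)\rho'=\Big[-\frac{i\kappa}{2Y}-\Big(\frac32-\rho\Big)\frac{Y'}{Y}\Big]\rho+O(\hat\rho).
\]
Let $X:=\rho e^{-\rho}$, so that $X'=(1-\rho)\rho'e^{-\rho}$.
The most singular term in the bracket is purely imaginary, whence
\begin{equation}\label{mon}
\big(|X|^2\big)'=-(3-2\re\rho)\frac{Y'}{Y}|X|^2+O(\hat\rho^2).
\end{equation}
By \eqref{as2}, $Y'/Y$ has the sign of $x$ for small $x\neq0$.
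On either side of the origin we conclude that $d|X|^2/d|x|\leq C\hat\rho^2$.
Since $X\to0$ as $x\to0$ and $|\rho|\leq2|X|$, integration yields $\hat\rho(x)^2\leq C|x|\hat\rho(x)^2$.
Hence $\rho=0$ near $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT:1}]
On a small disc $|\z|\leq r_1$ we define
\[
S:=Z^*\quad\text{for }\im\z\geq0,\qquad S:=Z-2iV_j\quad\text{in }\Sigma_j.
\]
By Proposition \ref{P:2}, both definitions give $\ov Z$ on the real axis.
By Morera's theorem, the bounded function $S$ is holomorphic off the closed rays \eqref{rays}.

If $m=1$, there are no such rays.
Then $S$ is holomorphic in the disc, and $x\mapsto Z(x)$ is real-analytic near $0$.

If $m\geq2$, let $S_+$ and $S_-$ be the boundary values of $S$ on the left and on the right of a ray. Cauchy's formula reads
\[
\ov{Z(x)}=\frac1{2\pi i}\oint_{|t|=r_1}\frac{S(t)}{t-x}\,dt+\sum_{j=1}^{m-1}\frac1{2\pi i}\int_0^{r_1e^{-i\vartheta_j}}\frac{S_+(t)-S_-(t)}{t-x}\,dt
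\]
for $0<|x|<r_1/2$.
The first term is real-analytic.
On the rays we have $|t-x|\geq|t|\sin\vartheta_j$ for all real $x$.
By \eqref{jump}, the other terms are therefore smooth on $\R$, the formula holds at $x=0$ too, and for $n\geq1$ their $n$-th derivatives are bounded by
\[
C^{n+1}n!\int_0^\infty e^{-r^{-k}/C}r^{-n-1}\,dr\leq C_1^{n+1}(n!)^{1+1/k}.
\]
So $x\mapsto Z(x)$ is of class $G^{1+1/k}=G^{2m/(2m-1)}$ near $0$.

In both cases $\eta=(\im Z)\circ(\re Z)^{-1}$ and $(\re Z)'(0)=1$, which proves $(i)$ and $(ii)$.
As $2m/(2m-1)\leq4/3$ for $m\geq2$, and $\eta$ is real-analytic away from stagnation points, we obtain $\eta\in G^{4/3}(I)$.
\end{proof}

\section{Smooth waves with a non-analytic profile}\label{S:4}

In this last section we show that the jumps in \eqref{jump} do occur.

\begin{thm}\label{MT:2}
Let $g>0$, $\omega\in\R$, and an integer $m\geq2$ be given.
For every sufficiently small $\e>0$, problem \eqref{P} with $\gamma\equiv\omega$, $I=\R$, and $\underline\eta=-2$ has a solution
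\[
\eta\in C^\infty(\R),\qquad\psi\in C^\infty(\ov\Omega),\qquad\eta=O(\e),
\]
which is $2\pi$-periodic in $x$ and has the following properties.
\begin{itemize}
\item[$(i)$] The origin is a stagnation point of order $m$, and $\eta$ is not real-analytic near $0$.
\item[$(ii)$] If $m$ is even, then the solution is even in $x$, and there is no $\alpha<2m/(2m-1)$ such that $\eta$ is of class $G^\alpha$ near $0$.
\item[$(iii)$] If $\omega\neq0$, then one of the streamlines is a real-analytic periodic graph $y=-1+O(\sqrt\e)$, which can be taken as an impermeable bed.
\end{itemize}
In particular, the exponent $4/3$ in Theorem \ref{MT:1} is optimal.
\end{thm}

\begin{remark}
For $\omega=0$ the fluid enters and leaves through the lower boundary of $\Omega$.
This cannot be avoided, because Hopf's lemma excludes stagnation points on the smooth surface of a nontrivial periodic irrotational flow over an impermeable bed.
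For odd $m\geq3$ we prove only the failure of analyticity, and not that the order $2m/(2m-1)$ is attained.
\end{remark}

We again normalise $2g=1$ and put $k=2m-1$.
Fix $j\in\{1,\dots,m-1\}$, with $j=m/2$ if $m$ is even.
Let $\Lambda$ be the segment of the ray $\vartheta=\vartheta_j$ which runs from $0$ to the point $\z_1$ with $\im\z_1=-4$.
For even $m$ we have $\vartheta_j=\pi/2$ and $\Lambda=[0,-4i]$.
Let $\cB$ be the set of functions $\nu$ in the H\"older space $C^{3/2}(\Lambda)$ which vanish together with $\nu'$ at both endpoints and satisfy $\|\nu\|_{C^{3/2}}\leq\delta_0$.
If $m$ is even, we require in addition that $\nu$ be purely imaginary.
The set $\cB$ is convex, and compact in $C^1(\Lambda)$.

For $\nu\in\cB$ we consider the periodic Cauchy integral
\begin{equation}\label{Cau}
P(\z):=\frac1{4\pi i}\int_\Lambda\nu(t)\cot\frac{t-\z}2\,dt,\qquad\z\notin\Lambda+2\pi\mathbb Z.
\end{equation}
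Its derivative is the same integral with $\nu'$ in place of $\nu$.
By the Plemelj--Privalov theorem \cite[Chapter 2]{Mu}, $P$ and $P'$ are H\"older continuous up to either side of $\Lambda$, endpoints included.
The boundary values satisfy $P_+-P_-=\nu$, and for $0<\beta\leq1/2$ the $C^{1+\beta}$ norms of $P$ on either side are bounded by a multiple of $\|\nu\|_{C^{1+\beta}}$.
We fix $\delta_0$ so that $|P|,|P'|\leq1/100$ for $|\im\z|\leq4$.

With $w(\z):=\sin^{2m}\z$ we define, for $-4\leq\im\z\leq0$,
\begin{equation}\label{ans}
\begin{aligned}
Z&:=\z-i\e w(1+2P^*),&\qquad V&:=\frac{Z-S}{2i}=-\e w(1+P+P^*),\\
S&:=\z+i\e w(1+2P),&\qquad W&:=\sqrt\e\,\sin^m\z\,\Big(\frac{(1+P+P^*)S'}{Z'}\Big)^{1/2},
\end{aligned}
\end{equation}
with the principal square root.
We take $\e$ so small that $|Z'-1|$, $|S'-1|$, and $|\omega W|$ are at most $1/100$ for all $\nu\in\cB$.
The function $Z$ is holomorphic in the open strip, whereas $S$, $V$, and $W$ may jump across $\Lambda+2\pi\mathbb Z$.
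By construction $W^2Z'=-VS'$, that is
\begin{equation}\label{E2}
i(V^2)'=Z'(V+W^2).
\end{equation}
On the real axis $S=\ov Z$, and therefore
\begin{equation}\label{BC2}
V=\im Z,\qquad\im(WZ')=0,\qquad|W|^2=-V.
\end{equation}
These are the boundary conditions \eqref{BC}. To obtain a flow of constant vorticity, it remains to remove the jump of $W-\omega V$.

\begin{prop}\label{P:3}
For each such $\e$ there is $\nu\in\cB$ such that $W-\omega V$ is holomorphic in the strip $-3<\im\z<0$, and such that, for some $C>0$ and all small $r=|t|$,
\begin{equation}\label{nu}
\exp(-Cr^{-k})\leq|\nu(t)|\leq\exp(-r^{-k}/C).
\end{equation}
If $m$ is even, then $\nu=i|\nu|$.
\end{prop}

\begin{proof}
In this proof constants may depend on $\e$, but not on $\nu\in\cB$. On $\Lambda$ we set
\[
q:=1+P^*+\frac{P_++P_-}2,\qquad b:=\frac{Z'\big(1+\omega(W_++W_-)\big)}q,
\]
and
\[
\cE[\nu](\z):=\frac{i}{w(\z)^2q(\z)}\exp\Big(\int_{\z_1}^\z\frac{ib(t)}{2\e w(t)}\,dt\Big).
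\]
Then $q$ is bounded in $C^{3/2}(\Lambda)$, $b$ is bounded in $C^{1/2}(\Lambda)$, and both differ from $1$ by at most $1/10$.
The function $w$ has no zeros on $\Lambda\setminus\{0\}$.
By the choice \eqref{rays} of the direction, $it^{-2m}\,dt=r^{-2m}\,dr$ along $\Lambda$.
Hence, for small $r$,
\begin{equation}\label{cE}
\exp(-Cr^{-k})\leq|\cE[\nu]|\leq\exp(-r^{-k}/C).
\end{equation}
This decay absorbs the poles in the formula
\[
\cE[\nu]'=\Big(\frac{ib}{2\e w}-\frac{2w'}w-\frac{q'}q\Big)\cE[\nu].
\]
So $\cE[\nu]$ is bounded in $C^{3/2}(\Lambda)$, and it vanishes at $0$ together with its derivative.

Suppose that $m$ is even, and call a function $F$ symmetric if $F(-\bar\z)=\ov{F(\z)}$.
As $\nu$ is purely imaginary, \eqref{Cau} shows that $P$ is symmetric.
Then so are $P^*$, $w$, $iZ$, $Z'$, $S'$, $V$, and $W$.
On $\Lambda=[0,-4i]$ the two boundary values of a symmetric function are complex conjugate.
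Thus $w$, $q$, $b$, and $i\,dt$ are real there, $q>0$, and $\cE[\nu]=i|\cE[\nu]|$.

Choose a smooth function $\chi\geq0$ on $\Lambda$ which equals $1$ for $\im\z\geq-3$ and vanishes near $\z_1$.
If $\theta>0$ is small, $\nu\mapsto\theta\chi\cE[\nu]$ maps $\cB$ into itself.
This map is continuous in the $C^1$ topology.
Indeed, a sequence in $\cB$ which converges in $C^1$ converges in $C^{5/4}$, so the corresponding $q$ and $b$ converge uniformly.
The images then converge pointwise, and hence in $C^1$ because $\cB$ is compact.
By Schauder's theorem there is a fixed point $\nu$, and \eqref{nu} follows from \eqref{cE}.

We have $V_+-V_-=-\e w\nu$ and $V_++V_-=-2\e wq$, so that $D:=V_+^2-V_-^2=2\e^2w^2q\nu$.
Where $\chi=1$, the fixed point equation gives $D'=ibD/(2\e w)$, that is
\[
iD'=Z'\big(1+\omega(W_++W_-)\big)(V_+-V_-).
\]
On the other hand, \eqref{E2} holds on both sides of $\Lambda$, whence
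\[
iD'=Z'\big(V_+-V_-+(W_++W_-)(W_+-W_-)\big).
\]
Since $W_++W_-\neq0$ on $\Lambda\setminus\{0\}$, we conclude that $W_+-W_-=\omega(V_+-V_-)$ for $\im\z\geq-3$.
The claim follows from periodicity and Morera's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT:2}]
Let $\nu$ be as in Proposition \ref{P:3} and put $f:=W-\omega V$.
By \eqref{nu}, $P$ is smooth in the closed upper half-plane.
Hence $Z$ is smooth in the closed strip, and the boundary values of $f$ on $\R$ are smooth.
Being holomorphic and continuous up to $\R$, the function $f$ is smooth up to $\R$.
Since $|Z'-1|\leq1/100$, the map $Z$ is injective on the strip.
Moreover $Z(\z+2\pi)=Z(\z)+2\pi$ and $Z=\z+O(\e)$.
So $\Gamma:=Z(\R)$ is the graph of a smooth periodic function $\eta=O(\e)$, and for small $\e$ the image of the strip $-3<\im\z\leq0$ contains $\ov\Omega$. We define
\[
\psi(x,y):=\frac{\omega y^2}2+\im\int_0^{Z^{-1}(x+iy)}f\,dZ.
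\]
Then $\Delta\psi=\omega$ and $\psi_y+i\psi_x=\omega y+f\circ Z^{-1}$, which on $\Gamma$ equals $W\circ Z^{-1}$.
By \eqref{BC2}, $\psi=0$ and $|\nabla\psi|^2+y=0$ on $\Gamma$, so \eqref{P} holds with $Q=0$.
As $\nabla\psi$ is periodic and $\psi=0$ on $\Gamma$, the function $\psi$ is periodic.
If $m$ is even, the symmetry of $iZ$ and $f$ shows that $\eta$ and $\psi$ are even in $x$.

The function $\psi-\omega y^2/2$ is harmonic, and it is $O(\sqrt\e)$ together with its gradient.
If $\omega\neq0$, the implicit function theorem, applied to $\psi=\omega/2$ near $y=-1$, gives $(iii)$.

By \eqref{ans}, the origin is a stagnation point of order $m$.
If $\eta$ were real-analytic near $0$, then $Z$ would extend holomorphically to a disc around $0$ by the Schwarz reflection principle.
The function $Z^*$ would be holomorphic in this disc and equal to $\z+i\e w(1+2P)$ in its upper half, hence everywhere off $\Lambda$.
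This would force $\nu=0$ near $0$, contrary to \eqref{nu}. So $(i)$ holds.

To prove $(ii)$, let $m$ be even and assume that $\eta$ is of class $G^\alpha$ near $0$, where we may take $\alpha>1$.
We first transfer this regularity to $Z$.
Choose a bounded subdomain of $\Omega$ with $G^\alpha$ boundary which contains a neighbourhood of $0$ in $\Gamma$.
On such a domain, harmonic functions with $G^\alpha$ boundary values are of class $G^\alpha$ up to the boundary \cite[Chapter 8]{LM}.
Hence so is the Green function, away from its pole.
Near $0$ it is the imaginary part of a holomorphic function $K$, and by Hopf's lemma the real $G^\alpha$ function $x\mapsto K(x+i\eta(x))$ has non-vanishing derivative.
The function $K\circ Z$ is real on the real axis, so it is real-analytic there by reflection.
It follows that $\re Z$, and then $Z$, is of class $G^\alpha$ on the real axis near $0$.
By \eqref{ans}, the Taylor coefficients of $wP$ at $0$ are $O(C^n(n!)^{\alpha-1})$.
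As $w$ is analytic with a zero of finite order, the same holds for the Taylor coefficients $P_n$ of $P$.

On the other hand, the kernel in \eqref{Cau} differs from $2/(t-\z)$ by a function which is holomorphic for small $\z$, and $\nu=i|\nu|$ on $[0,-4i]$. Therefore
\[
|P_n|\geq\frac1{2\pi}\int_0^4|\nu(-ir)|\,r^{-n-1}\,dr-C^{n+1}.
\]
We keep only the part $n^{-1/k}/2\leq r\leq n^{-1/k}$ of the integral and use \eqref{nu}.
This gives $|P_n|\geq C^{-n}n^{n/k}$ for large $n$, with a new constant $C$.
Hence $\alpha\geq1+1/k=2m/(2m-1)$, which is $(ii)$.
The case $m=2$ shows that the exponent $4/3$ is optimal.
\end{proof}

\end{document}
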